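\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newcommand{\ra}{\rightarrow}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fm}{\mathfrak m}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Pic}{Pic}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[theorem]{Remark}
\newtheorem{ex}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}
\title[Mukai's conjecture for projective bundles]{Unbounded failure of Mukai's conjecture for projective bundles over curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Mukai's conjecture predicts that $K_X\otimes A^{n+c}$ is normally generated whenever $A$ is ample on a smooth $n$-fold $X$ and $c\ge2$. Counterexamples have recently been found for $c=2$ and $c=3$. We construct counterexamples for every $c$, all of which are projective bundles over curves. One can take $c$ of the order of $\log n$.
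\end{abstract}
\maketitle

\section{Introduction}\label{intro}

Let $X$ be a smooth complex projective variety of dimension $n$ and let $A$ be an ample line bundle on $X$. \emph{Mukai's conjecture}, as extended from surfaces to arbitrary dimension (see \cite{el,cp}), asserts that $K_X\otimes A^{n+2+p}$ has property $N_p$ for every $p\ge0$ (definitions are recalled in Section \ref{back}). In particular, $K_X\otimes A^{n+c}$ should be normally generated for all $c\ge2$.

For $n=1$, this follows from a theorem of Green \cite{gr}. It holds in all dimensions if $A$ is very ample \cite{el}, or more generally ample and generated \cite{bl}. For arbitrary ample $A$, projective bundles over curves have been a test case since the work of Butler \cite{bu}, who proved that $K_X\otimes A^{2n+1}$ is normally generated on such a variety. E.~Park verified the conjecture for several classes of them \cite{p1,p2}, and Dao has shown that $K_X\otimes A^{n+2}$ is very ample on all of them \cite{dao}. Very recently, Caucci and J.~Park \cite{cp} disproved the general conjecture. They found a surface $S$ on which $K_S\otimes A^5$ is not normally generated and, for each $n\ge3$, a projective bundle of dimension $n$ over $S$ on which $K_X\otimes A^{n+2}$ is not normally generated. These examples have $c\le3$, and it is noted in \cite[Remark 2.12]{cp} that the method does not seem to give counterexamples for $p\ge2$. They leave open both the case of projective bundles over curves and the possibility of repairing the conjecture by replacing $2$ with a larger constant.

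We answer both questions in the negative. Our main result (Theorem \ref{main}) states that, for every $c\ge2$, every curve of genus $g\ge6c-3$ and every sufficiently large $n$, there is a projective bundle $X$ of dimension $n$ over the curve, with an ample line bundle $A$, such that $K_X\otimes A^{n+c}$ is very ample, and even $(c-1)$-jet ample, but is not normally generated. For a suitable genus, any $n\ge200^c$ will do (Corollary \ref{clog}). It follows that Mukai's conjecture is false for every $p$, and that no bound of the form $n+f(p)$ can replace $n+2+p$ (Corollary \ref{cmukai}).

Section \ref{back} fixes notation and recalls what we need about slopes. In Section \ref{deg1}, we construct some stable bundles of degree $1$. Section \ref{mult} contains the central estimate, which shows that a certain multiplication map of sections on the curve is not surjective. In Section \ref{adj}, we transfer this to a projective bundle and deduce the main result. Section \ref{range} gives a numerical example and describes the range that remains undecided.

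The study of multiplication maps through slopes of kernel bundles is due to Butler \cite{bu}. Extensions by trivial bundles, as in Section \ref{deg1}, are the basic examples of higher rank Brill-Noether theory in small slope \cite{bgn}, and elementary transformations of direct sums are a familiar source of stable bundles (see for instance \cite{ln}). The grading which a direct sum induces on a section ring is also used in \cite[Section 3]{cp}. There the obstruction has weight $0$, whereas ours has weight $1$.

\section{Background and some known results}\label{back}

An ample line bundle $L$ on $X$ is \emph{normally generated}, or has \emph{property $N_0$}, if $S^jH^0(L)\ra H^0(L^j)$ is surjective for all $j\ge1$. It has \emph{property $N_p$} if, in addition, the minimal resolution of the ideal of $X$ in $\PP(H^0(L))$ begins with quadrics and is linear for the first $p$ steps. We use only the fact that $N_p$ implies $N_0$. The bundle $L$ is \emph{$(c-1)$-jet ample} if
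\[
H^0(L)\ra H^0\bigl(L\otimes\cO_X/\fm_{y_1}^{k_1}\cdots\fm_{y_l}^{k_l}\bigr)
\]
is surjective for all distinct points $y_i\in X$ and all positive integers $k_i$ with $\sum k_i=c$. For $c\ge2$, this implies that $L$ is very ample. The $c$-th power of a very ample line bundle is $(c-1)$-jet ample (see \cite{bs}).

Throughout, $C$ is a smooth complex projective curve of genus $g\ge2$. A vector bundle $E$ on $C$ has rank $n_E$ and degree $d_E$, and $\mu^-(E)$ denotes the least slope of a non-zero quotient bundle of $E$. We call $E$ \emph{nef} if $\mu^-(E)\ge0$ and \emph{ample} if $\mu^-(E)>0$.

For a bundle $W$ of rank $n$, let $\pi:X=\PP(W)\ra C$ be the bundle of one-dimensional quotients and $H$ its tautological line bundle. Then $\dim X=n$, $\pi_*H^j=S^jW$ for $j\ge0$ and
\begin{equation}\label{ecan}
K_X\otimes H^{n+c}\simeq H^c\otimes\pi^*(K_C\otimes\det W).
\end{equation}

\begin{prop}\label{pslope}
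Let $E$, $F$ and $W$ be non-zero vector bundles on $C$.
\begin{enumerate}
\item[(i)] $\mu^-(E\otimes F)=\mu^-(E)+\mu^-(F)$ and $\mu^-(S^jE)=j\mu^-(E)$.
\item[(ii)] If $\mu^-(E)>2g-2$, then $H^1(E)=0$. If $\mu^-(E)>2g-1$, then $E$ is generated.
\item[(iii)] The line bundle $H$ on $\PP(W)$ is ample if and only if $\mu^-(W)>0$.
\end{enumerate}
\end{prop}

For (i) and (ii), see \cite[Sections 1 and 2]{bu}; for (iii), see \cite{ha}.

We shall also use the following immediate consequences of the definitions. An extension of nef bundles is nef. A nef bundle which is not ample has a stable quotient of degree $0$. A bundle of degree $1$ is ample if and only if it is stable, and this happens if and only if all its subsheaves of smaller rank have degree $\le0$.

The next result, from \cite{bu}, is included for comparison and plays no part in our construction.

\begin{prop}\label{pbutler}
If $X$ is a projective bundle of dimension $n$ over a curve and $A$ is ample, then $K_X\otimes A^q$ is normally generated for $q\ge2n+1$.
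\end{prop}

\section{Stable bundles of degree 1}\label{deg1}

Fix a line bundle $G$ of degree $1$ with $h^0(G)=0$, two distinct points $p_1,p_2\in C$ and an integer $r$ with $2\le r\le g$. By Riemann-Roch, $h^1(G^*)=g$ and $h^1(G^*(p_i))=g-1$. So each of the natural surjections
\begin{equation}\label{enat}
H^1(G^*)\ra H^1(G^*(p_i)),\qquad i=1,2,
\end{equation}
has a kernel of dimension $1$. Since $r-1\le g-1$, we can choose a subspace $U^*\subset H^1(G^*)$ of dimension $r-1$ on which both maps are injective. Let $U$ be its dual. The inclusion of $U^*$ is an element of $\Ext^1(G,U\otimes\cO_C)$ and defines an extension
\begin{equation}\label{eE}
0\ra U\otimes\cO_C\ra E\stackrel{\alpha}{\ra}G\ra0.
\end{equation}
From now on, $E$ denotes this bundle, which has rank $r$ and degree $1$. For $p\in\{p_1,p_2\}$, put $E_p:=\alpha^{-1}(G(-p))$. This is an extension of $G(-p)$ by $U\otimes\cO_C$, so it is nef of degree $0$.

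\begin{lem}\label{lE}
Let $p\in\{p_1,p_2\}$.
\begin{enumerate}
\item[(i)] Any non-zero homomorphism $\phi$ from $E_p$ to a stable bundle $S$ of degree $0$ is the composite of $\alpha:E_p\ra G(-p)$ and an isomorphism $G(-p)\ra S$.
\item[(ii)] $E$ is stable.
\end{enumerate}
\end{lem}

\begin{proof}
(i): Suppose that $\phi$ is non-zero on $U\otimes\cO_C$. Then $S$ has a non-zero section, so $S\simeq\cO_C$, and the restriction of $\phi$ is a non-zero element of $U^*$. Since it extends to $E_p$, this element lies in the kernel of the connecting map $U^*\ra\Ext^1(G(-p),\cO_C)$. But this map is the restriction of \eqref{enat}, which is injective. Hence $\phi$ factors through a non-zero homomorphism $G(-p)\ra S$, and this is an isomorphism by stability.

(ii): The bundle $E$ is nef. A surjection from $E$ to a stable bundle $S$ of degree $0$ would be non-zero on $E_p$, hence zero on $U\otimes\cO_C$ by (i). Then $S$ would be a quotient of $G$, which is impossible. So $E$ is ample.
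\end{proof}

\begin{lem}\label{lF}
Let $T$ be a vector bundle of positive degree and let $s\ge n_T$. Then there is a stable bundle $F$ of rank $s$ and degree $1$ with $\Hom(F,T)\ne0$.
\end{lem}

\begin{proof}
Among the subsheaves of $T$ of positive degree, take one of least rank. It contains a subsheaf $F_0$ of the same rank and of degree $1$. By minimality, all subsheaves of $F_0$ of smaller rank have degree $\le0$, so $F_0$ is stable.

It is now enough to show that any stable bundle $F'$ of degree $1$ is a quotient of a stable bundle of degree $1$ and rank $n_{F'}+1$. By Riemann-Roch, $h^1(F'^*)>0$, so there is a non-split extension
\[
0\ra\cO_C\ra F''\ra F'\ra0.
\]
The bundle $F''$ is nef. A surjection from $F''$ to a stable bundle $S$ of degree $0$ cannot factor through the ample bundle $F'$. It would therefore restrict to an isomorphism $\cO_C\ra S$ and split the extension. So $F''$ is ample, as required.
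\end{proof}

The direct sum of two stable bundles of degree $1$ has degree $2$. The next proposition brings the degree back to $1$ without losing ampleness.

\begin{prop}\label{pglue}
Let $F$ be a stable bundle of degree $1$ with $n_F\ge2$ and let $p\in\{p_1,p_2\}$. Then there is an exact sequence
\[
0\ra W\ra E\oplus F\ra\CC_p\ra0
\]
in which $W$ is stable of degree $1$.
\end{prop}

\begin{proof}
Write $G|_p:=G/G(-p)\simeq\CC_p$. We claim that some homomorphism $\lambda:F\ra G|_p$ does not lift to a homomorphism $F\ra G$. Indeed, the image of a non-zero homomorphism $F\ra G$ has positive degree, so every such homomorphism is surjective. Hence the evaluation map
\[
\Hom(F,G)\otimes\cO_C\ra F^*\otimes G
\]
is injective on every fibre. If it were surjective at $p$, it would be an isomorphism. This is impossible, since $F^*\otimes G$ has degree $n_F-1>0$. The claim follows.

Let $W\subset E\oplus F$ be the sheaf of pairs $(x,y)$ with $\alpha(x)|_p=\lambda(y)$. The second projection gives an exact sequence
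\[
0\ra E_p\ra W\ra F\ra0,
\]
so $W$ is nef of degree $1$. Suppose that $\phi:W\ra S$ is a surjection onto a stable bundle of degree $0$. Since $F$ is ample, $\phi$ is non-zero on $E_p$. By Lemma \ref{lE}(i), we may assume that $S=G(-p)$ and that $\phi$ agrees with $\alpha$ on $E_p$. The homomorphism
\[
W\ra G,\qquad(x,y)\mapsto\alpha(x)-\phi(x,y),
\]
then vanishes on $E_p$, so it is induced by some $\psi:F\ra G$. Reducing modulo $G(-p)$ gives $\psi(y)|_p=\alpha(x)|_p=\lambda(y)$ for all local sections $(x,y)$ of $W$. Thus $\psi$ lifts $\lambda$, a contradiction. So $W$ is ample, and hence stable.
\end{proof}

The last result of this section shows that the line bundles we shall consider separate points and jets well. Very ampleness is also a special case of \cite{dao}.

\begin{lem}\label{ljet}
Let $W$ be a stable bundle of degree $1$, let $B$ be a line bundle of degree $2g-1$ and let $c\ge1$. Then $L:=H^c\otimes\pi^*B$ is $(c-1)$-jet ample on $\PP(W)$.
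\end{lem}

\begin{proof}
Let $Z$ be the subscheme defined by $\fm_{y_1}^{k_1}\cdots\fm_{y_l}^{k_l}$, where $\sum k_i=c$. The bundle $H$ becomes very ample after twisting by a line bundle from $C$, so the sheaf homomorphism $\pi_*L\ra\pi_*(L|_Z)$ is surjective. We must show that its kernel $R\subset B\otimes S^cW$ has $H^1(R)=0$.

For $y\in\PP(W)$, the subsheaf $W_y:=\pi_*(H\otimes\fm_y)$ has colength $1$ in $W$. Any quotient bundle of $W_y$ has colength at most $1$ in a quotient bundle of $W$, so $W_y$ is nef. Multiplication gives a homomorphism
\[
B\otimes W_{y_1}^{\otimes k_1}\otimes\cdots\otimes W_{y_l}^{\otimes k_l}\ra R
\]
whose cokernel is a torsion sheaf. The source has $\mu^-\ge2g-1$, so its $H^1$ vanishes by Proposition \ref{pslope}. Hence $H^1(R)=0$.
\end{proof}

\section{A multiplication map}\label{mult}

Fix a line bundle $B$ of degree $2g-1$ and an integer $c\ge2$, and put
\[
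m:=2c-1.
\]
By \eqref{eE}, the elements of $U$ are sections of $E$, so we can multiply by elements of the symmetric algebra of $U$. For $0\le j\le i$, let $E^i_j$ be the image of $S^{i-j}U\otimes S^jE\ra S^iE$, and put $E^i_{-1}:=0$. If we split \eqref{eE} locally by means of a section $z$, then $E^i_j$ consists of the polynomials of degree at most $j$ in $z$. So the $E^i_j$ are subbundles which filter $S^iE$, and
\begin{equation}\label{efilt}
E^i_j/E^i_{j-1}\simeq S^{i-j}U\otimes G^j.
\end{equation}
In particular they are nef, and $H^1(B\otimes E^i_j)=0$. It follows that $H^0(B\otimes S^jE)\ra H^0(B\otimes G^j)$ is surjective. For $0\le j\le c$, choose a subspace
\[
Z_j\subset H^0(B\otimes S^jE)
\]
which maps isomorphically onto $H^0(B\otimes G^j)$. By Riemann-Roch, $\dim Z_j=g+j$.

\begin{lem}\label{lgen}
$H^0(B\otimes S^cE)=\sum_{j=0}^cS^{c-j}U\cdot Z_j$.
\end{lem}

\begin{proof}
The subspace $S^{c-j}U\cdot Z_j$ lies in $H^0(B\otimes E^c_j)$ and maps onto $S^{c-j}U\otimes H^0(B\otimes G^j)$ under \eqref{efilt}. Hence
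\[
H^0(B\otimes E^c_j)=S^{c-j}U\cdot Z_j+H^0(B\otimes E^c_{j-1}),
\]
and the lemma follows by induction on $j$.
\end{proof}

Now consider the bundle
\[
N:=\bigoplus_{j=0}^cZ_j\otimes S^{m-j}E
\]
and the multiplication map $N\ra B\otimes S^mE$. Since $\mu^-(B\otimes S^cE)>2g-1$, the bundle $B\otimes S^cE$ is generated. So $H^0(B\otimes S^cE)\otimes S^{c-1}E\ra B\otimes S^mE$ is surjective. Its image is contained in that of $N$, by Lemma \ref{lgen} and the inclusion
\begin{equation}\label{emove}
S^{c-j}U\cdot S^{c-1}E\subset S^{m-j}E.
\end{equation}
We therefore have an exact sequence of vector bundles
\begin{equation}\label{eM}
0\ra M\ra N\ra B\otimes S^mE\ra0.
\end{equation}

The bundle $S^iE$ has rank $s_i:=\binom{i+r-1}{i}$ and slope $i/r$. The sum of its degree and its rank is thus
\[
\sigma_i:=\frac{i+r}{r}\,s_i=\binom{i+r}{i}.
\]
From \eqref{eM}, we obtain
\begin{align}
n_M&=\sum_{j=0}^c(g+j)s_{m-j}-s_m,\label{erank}\\
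d_M+n_M&=\sum_{j=0}^c(g+j)\sigma_{m-j}-(2g-1)s_m-\sigma_m.\label{edeg}
\end{align}
Note that $n_M\ge(g-1)s_m\ge2$.

\begin{lem}\label{lest}
Suppose that $r=3m$. Then
\[
d_M+n_M<0\quad\mbox{and}\quad r+n_M\le2g\binom{4m}{m}.
\]
\end{lem}

\begin{proof}
For $1\le i\le m$, we have $\sigma_{i-1}/\sigma_i=i/(i+r)\le\frac14$. Hence
\begin{equation}\label{esum}
\sum_{j=0}^c(g+j)\sigma_{m-j}<\sigma_m\sum_{j\ge0}\frac{g+j}{4^j}=\left(\frac{4g}3+\frac49\right)\sigma_m.
\end{equation}
On the other hand, $s_m=\frac34\sigma_m$, so
\[
(2g-1)s_m+\sigma_m=\left(\frac{3g}2+\frac14\right)\sigma_m.
\]
By \eqref{edeg}, $d_M+n_M<\left(\frac7{36}-\frac g6\right)\sigma_m<0$.

Since $r\le s_m$ and $s_i\le\sigma_i$, it follows from \eqref{erank} and \eqref{esum} that $r+n_M\le2g\sigma_m$. Finally, $\sigma_m=\binom{4m}m$.
\end{proof}

\begin{rem}
When $r$ is large compared with $m$, the term $j=0$ dominates in $N$. The slope of $M$ is then close to that of the kernel of $H^0(B)\otimes\cO_C\ra B$, which is about $-2$, however large $c$ may be. The condition $d_M+n_M<0$ asks only that the slope be less than $-1$.
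\end{rem}

\begin{prop}\label{pmult}
Suppose that $d_M+n_M<0$ and let $s\ge n_M$. Then there is a stable bundle $F$ of rank $s$ and degree $1$ such that the multiplication map
\begin{equation}\label{emult}
H^0(B\otimes S^cE)\otimes H^0(B\otimes S^{c-1}E\otimes F)\ra H^0(B^2\otimes S^mE\otimes F)
\end{equation}
is not surjective.
\end{prop}

\begin{proof}
The bundle $T:=M^*\otimes K_C\otimes B^*$ has rank $n_M$ and degree $-d_M-n_M>0$. By Lemma \ref{lF}, there is a stable bundle $F$ of rank $s$ and degree $1$ with $\Hom(F,T)\ne0$. By Serre duality,
\[
H^1(M\otimes B\otimes F)\ne0.
\]
Since $N$ is nef, $H^1(N\otimes B\otimes F)=0$. Tensoring \eqref{eM} by $B\otimes F$, we conclude that
\begin{equation}\label{ebig}
\bigoplus_{j=0}^cZ_j\otimes H^0(B\otimes S^{m-j}E\otimes F)\ra H^0(B^2\otimes S^mE\otimes F)
\end{equation}
is not surjective.

By Lemma \ref{lgen}, the image of \eqref{emult} is spanned by products $(uz)w$ with $u\in S^{c-j}U$, $z\in Z_j$ and $w\in H^0(B\otimes S^{c-1}E\otimes F)$. We have $(uz)w=z(uw)$, and $uw\in H^0(B\otimes S^{m-j}E\otimes F)$ by \eqref{emove}. So the image of \eqref{emult} is contained in that of \eqref{ebig}.
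\end{proof}

\section{Adjoint bundles}\label{adj}

We keep the notation of Sections \ref{deg1} and \ref{mult}.

\begin{prop}\label{padj}
Suppose that $g\ge2c$, $d_M+n_M<0$ and $n\ge r+n_M$. Then there is a stable bundle $W$ of rank $n$ and degree $1$ such that, on $X=\PP(W)$, the line bundle $L:=K_X\otimes H^{n+c}$ is $(c-1)$-jet ample and
\[
S^2H^0(L)\ra H^0(L^2)
\]
is not surjective.
\end{prop}

\begin{proof}
Let $F$ be given by Proposition \ref{pmult} with $s=n-r\ge2$. Put $Q:=B^2\otimes S^mE\otimes F$ and let $\xi$ be a non-zero linear form on $H^0(Q)$ which vanishes on the image of \eqref{emult}.

We first consider $E\oplus F$. In the decomposition
\[
S^k(E\oplus F)=\bigoplus_{i=0}^kS^{k-i}E\otimes S^iF,
\]
call $i$ the weight. As $m=2c-1$, the bundle $Q$ is the summand of weight $1$ in $B^2\otimes S^{2c}(E\oplus F)$. Extend $\xi$ by zero on the other summands to obtain a linear form $\widetilde\xi$ on $H^0(B^2\otimes S^{2c}(E\oplus F))$. Let $v,v'$ be sections of $B\otimes S^c(E\oplus F)$, with components $v_i,v_i'$ of weight $i$. The component of weight $1$ in $vv'$ is $v_0v_1'+v_0'v_1$, which lies in the image of \eqref{emult}. Hence
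\begin{equation}\label{ekill}
\widetilde\xi(vv')=0\quad\mbox{for all }v,v'\in H^0(B\otimes S^c(E\oplus F)).
\end{equation}

Next we choose a point at which to modify $E\oplus F$. There is an exact sequence
\[
0\ra Q(-2cp_1-2cp_2)\ra Q(-2cp_1)\oplus Q(-2cp_2)\ra Q\ra0.
\]
The first term has $\mu^->4g-2-4c\ge2g-2$, so its $H^1$ vanishes. Thus
\[
H^0(Q)=H^0(Q(-2cp_1))+H^0(Q(-2cp_2)),
\]
and there is a point $p\in\{p_1,p_2\}$ such that $\xi$ is non-zero on $H^0(Q(-2cp))$.

Apply Proposition \ref{pglue} at this point. We obtain a stable bundle $W$ of rank $n$ and degree $1$ with
\[
(E\oplus F)(-p)\subset W\subset E\oplus F.
\]
The second inclusion makes $\bigoplus_kS^kW$ a subalgebra of $\bigoplus_kS^k(E\oplus F)$. The first shows that $B^2\otimes S^{2c}W$ contains $Q(-2cp)$. So the restriction of $\widetilde\xi$ to $H^0(B^2\otimes S^{2c}W)$ is non-zero, while by \eqref{ekill} it vanishes on all products of two sections of $B\otimes S^cW$. In other words, for $L:=H^c\otimes\pi^*B$ on $X=\PP(W)$, the map $S^2H^0(L)\ra H^0(L^2)$ is not surjective. By Lemma \ref{ljet}, $L$ is $(c-1)$-jet ample.

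It remains to write $L$ as an adjoint bundle. Both $B$ and $K_C\otimes\det W$ have degree $2g-1$. Since $\Pic^0(C)$ is divisible, there is a line bundle $P$ of degree $0$ with
\[
B\simeq K_C\otimes\det W\otimes P^{n+c}.
\]
By \eqref{ecan}, $L\simeq K_X\otimes(H\otimes\pi^*P)^{n+c}$. Replacing $W$ by $W\otimes P$ leaves $X$ unchanged and replaces $H$ by $H\otimes\pi^*P$. This completes the proof.
\end{proof}

We can now prove our main result.

\begin{theorem}\label{main}
Let $c\ge2$, let $C$ be any smooth complex projective curve of genus $g\ge6c-3$ and let
\[
n\ge2g\binom{8c-4}{2c-1}.
\]
Then there is a stable bundle $W$ of rank $n$ and degree $1$ on $C$ such that the $n$-fold $X=\PP(W)$ and its tautological line bundle $A$ have the following properties.
\begin{enumerate}
\item[(i)] $A$ is ample;
\item[(ii)] $L:=K_X\otimes A^{n+c}$ is $(c-1)$-jet ample, and in particular very ample;
\item[(iii)] $S^2H^0(L)\ra H^0(L^2)$ is not surjective, so $L$ is not normally generated.
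\end{enumerate}
\end{theorem}

\begin{proof}
Take $r=3m=6c-3$, so that $2\le r\le g$ and $g\ge2c$. By Lemma \ref{lest}, $d_M+n_M<0$ and $n\ge r+n_M$. Now (ii) and (iii) follow from Proposition \ref{padj}, and (i) from Proposition \ref{pslope}(iii).
\end{proof}

\begin{cor}\label{clog}
Suppose that $c\ge2$ and $n\ge200^c$. Then there are a projective bundle $X$ of dimension $n$ over a curve and an ample line bundle $A$ on $X$ such that $K_X\otimes A^{n+c}$ is very ample but not normally generated.
\end{cor}

\begin{proof}
Take $g=6c-3=3m$. Expanding $(1+3)^{4m}$ gives $\binom{4m}m\le(256/27)^m<10^m$. Hence
\[
2g\binom{4m}m<6m\cdot10^m=\frac{12c-6}{10}\cdot100^c\le200^c,
\]
and the theorem applies.
\end{proof}

\begin{cor}\label{cmukai}
For every $p\ge0$, Mukai's conjecture for property $N_p$ is false for projective bundles over curves in all dimensions $n\ge200^{p+2}$. Moreover, for no $p$ is there an integer $f(p)$ such that $K_X\otimes A^{n+f(p)}$ has property $N_p$ for all smooth projective $n$-folds $X$, all ample $A$ and all $n$.
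\end{cor}

\begin{proof}
Since $N_p$ implies $N_0$, the first statement is Corollary \ref{clog} with $c=p+2$. The same corollary with $c=f(p)$ excludes $f(p)\ge2$. If $f(p)\le1$, take $X=\PP^n$ and $A=\cO_{\PP^n}(1)$ when $f(p)\le 0$, and an elliptic curve with $A$ of degree $1$ when $f(p)=1$; in these cases the adjoint bundle has no sections or is not very ample, respectively.
\end{proof}

\section{The range of failure}\label{range}

For a given $c$, the bounds of Theorem \ref{main} can be improved by evaluating \eqref{erank} and \eqref{edeg} exactly.

\begin{ex}
Take $c=2$, $r=7$ and $g\ge7$. Then $m=3$ and
\[
(s_1,s_2,s_3)=(7,28,84),\qquad(\sigma_1,\sigma_2,\sigma_3)=(8,36,120).
\]
We find
\[
d_M+n_M=(164g+52)-(168g+36)=16-4g<0
\]
and $n_M=119g-42$. By Proposition \ref{padj}, for every curve of genus $g\ge7$ and every $n\ge119g-35$, there is a projective bundle of dimension $n$ over the curve on which $K_X\otimes H^{n+2}$ is not normally generated. For $g=7$, this gives all $n\ge798$.
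\end{ex}

The following table summarises the behaviour of $K_X\otimes A^q$, as $X$ runs over the projective bundles of dimension $n$ over curves and $A$ over the ample line bundles on $X$.

\medskip
\begin{center}
\begin{tabular}{l|l|l}
Range of $q$ & $K_X\otimes A^q$ is & Reference\\
\hline
$q\ge n+2$ & always very ample & \cite{dao}\\
$n+2\le q\le n+\log_{200}n$ & not always normally generated & Corollary \ref{clog}\\
$q\ge2n+1$ & always normally generated & Proposition \ref{pbutler}
\end{tabular}
\end{center}
\medskip

Let $c(n)$ be the least integer such that $K_X\otimes A^{n+c}$ is normally generated for all these pairs $(X,A)$ and all $c\ge c(n)$. Mukai's conjecture predicts $c(n)\le2$, whereas we have shown that
\[
\log_{200}n<c(n)\le n+1\qquad\mbox{for }n\ge200^2.
\]
We do not know the true order of growth. In our construction, the rank of $E$ is linear in $c$, and the exponential bound on $n$ comes entirely from the rank of $F$. Since both $n$ and $g$ increase with $c$, the examples do not decide the conjecture for ruled surfaces, nor whether $c$ can be bounded in terms of the genus alone.

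\end{document}
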